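\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Fb}{\overline F}
\newcommand{\AAut}{\mathbf{Aut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\carac}{\mathrm{char}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

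\begin{document}

\title{Realisation of arbitrary algebraic groups as automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group scheme of finite type over a field $F$, not assumed linear, smooth or connected. We give a necessary and sufficient condition for $G$ to be the automorphism group scheme of a smooth, projective, geometrically connected $F$-variety. Without any condition, $G$ is an open subgroup of such a group scheme; this answers a question of Brion and Schr\"oer. In characteristic zero, the variety can be taken of dimension $\dim(G)+1$, which is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The automorphisms of a projective variety $X$ over a field $F$ form a group scheme $\AAut(X)$, locally of finite type (\cite{MO}, Theorem 3.7). Call $X$ \emph{nice} if it is smooth, projective and geometrically connected. We study the following inverse problem (compare \cite{F2}, Question 1.1).

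\begin{qu}\label{Question}
Which algebraic groups over $F$ are of the form $\AAut(X)$, for a nice $F$-variety $X$?
\end{qu}

The answer is known for two classes of groups. An abelian variety occurs exactly when it has finitely many group automorphisms over $\Fb$. This is due to Lombardo and Maffei \cite{LM} over $\mathbb C$, to Blanc and Brion \cite{BB} over algebraically closed fields, and to Florence \cite{F1} over any field. Every linear algebraic group occurs, by the main theorem of Florence's paper \cite{F2}, where $X$ is a blow-up of a projective space of large dimension. For finite \'etale groups, Bragg \cite{Bg} obtains a curve.

For the neutral component $\AAut^0(X)$, there are results on all connected groups. In characteristic zero, Brion \cite{B2} realises those of dimension $n$ with $X$ nice of dimension $2n$. Over any field, Brion and Schr\"oer \cite{BS} realise them with $X$ projective and geometrically integral. They leave open whether $X$ can be taken smooth in positive characteristic.

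Theorem \ref{MainTh} answers Question \ref{Question} for all groups and all fields, and gives a positive answer to the question of Brion and Schr\"oer. In characteristic zero, it also provides the optimal dimension $\dim(G)+1$. To our knowledge, this bound is new even for linear groups, and even for $\AAut^0$.

The Theorem is stated in Section \ref{SecThm} and proved in Section \ref{SecProof}. Section \ref{SecConv} lists the main results that we quote. The remaining sections form two independent parts.
\begin{enumerate}
\item Sections \ref{SecDelta} and \ref{SecInd} reduce the problem to linear groups, by computing the automorphism group scheme of an induced variety $G\times^HY$. When $G$ is an abelian variety and $H$ is finite, this construction, and the extra automorphisms that it produces, are those of \cite{LM} and \cite{BB}; see also \cite{F1}.
\item Sections \ref{SecCurve} to \ref{SecLin} realise a linear group $H$ in dimension $\dim(H)+1$, in characteristic zero. We borrow from \cite{B2} the idea of recovering a group as the centraliser of the right translations on a compactification. Free actions on complete intersections go back to Godeaux and Serre \cite{S}.
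\end{enumerate}
In positive characteristic, the linear case is supplied by \cite{F2}. In characteristic zero, our proof does not depend on that paper.

\section{Statement of the Theorem.}\label{SecThm}

An algebraic group $G$ over $F$ determines two abelian varieties over $\Fb$. The first one, $A$, is the quotient of $(\overline G)^0_{\mathrm{red}}$ by its largest smooth connected affine normal subgroup (Chevalley's theorem). The second one, $B$, is the largest abelian subvariety of $\overline G$. The natural homomorphism $B\to A$ has finite kernel. Write $A/B$ for its cokernel. Say that $G$ is \emph{admissible} if
\[\Aut_{gp}(B)\ \text{ is finite, and }\ \Hom_{gp}(A/B,B)=0.\]
For an ample line bundle $\cL$ on a nice variety $X$, let $\AAut(X,[\cL])\subset\AAut(X)$ be the open subgroup that fixes the numerical class of $\cL$.

\begin{thm}\label{MainTh}
Let $G$ be a group scheme of finite type over a field $F$.
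\begin{enumerate}
\item There exists a nice $F$-variety $X$ with $G\simeq\AAut(X)$ if and only if $G$ is admissible.
\item There always exist a nice $F$-variety $X$ and an ample line bundle $\cL$ on $X$, with $G\simeq\AAut(X,[\cL])$. In particular, $G^0\simeq\AAut^0(X)$.
\item If $\carac(F)=0$, the varieties in (1) and (2) can be taken of dimension $\dim(G)+1$.
\end{enumerate}
\end{thm}

The bound in (3) is sharp for every value of $\dim(G)$, and (3) is false in positive characteristic. See Remarks \ref{RemSharp} and \ref{RemCharp}.

\begin{ex}
If $G$ is linear, then $A=B=0$. If $G$ is an abelian variety, then $A=B=\overline G$. So (1) contains the two known cases.

Let $S$ be an extension of an elliptic curve $E$ by $\Gm$ or $\Ga$, whose class over $\Fb$ has infinite order. Then $\overline S$ contains no non-zero abelian variety. Hence all powers $S^r$ are automorphism groups of nice varieties, although their quotients $E^r$ are not, for $r\geq2$. The group $E\times S$ is not admissible, although $E$ and $S$ are.
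\end{ex}

\begin{rem}
Connectedness of $X$ matters, already for abelian varieties: $E\times E$ is the automorphism group of a disjoint union of two nice varieties, geometrically non-isomorphic and each with group $E$. On the other hand, our proof of ``only if'' in (1) applies to every projective, geometrically integral and geometrically normal $X$.
\end{rem}

\section{Conventions, notation.}\label{SecConv}

An algebraic group is a group scheme of finite type over $F$. Subgroups, kernels and fibres are scheme-theoretic. Quotients of groups and products of subgroups are taken in the fppf sense. A bar denotes extension of scalars to an algebraic closure $\Fb$. We write $\Aut(\overline X)$ for $\AAut(X)(\Fb)$.

\subsection{Structure of algebraic groups.}\label{Structure}
Let $G$ be an algebraic group.
\begin{itemize}
\item[(S1)] There is a smallest normal subgroup $D\subset G$ with affine quotient, the \emph{anti-affine part} of $G$. It is smooth, connected, and central in $G^0$. It is the largest subgroup with $\cO(D)=F$, and its formation commutes with field extensions (\cite{B4}, Theorem 1).
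\item[(S2)] There is an affine normal subgroup $N\subset G$ with $G/N$ proper (\cite{B4}, Theorem 2).
\item[(S3)] If $N\subset G$ is normal and $G/N$ is finite, then $G=N\Phi$ for some finite subgroup $\Phi\subset G$ (\cite{B3}, Theorem 1.1).
\end{itemize}

\subsection{Actions.}
\begin{itemize}
\item[(A1)] (Blanchard's Lemma; \cite{B4}, Theorem 7.2.1.) Let $f:X\to X'$ be a proper morphism of $F$-schemes of finite type, with $f_*\cO_X=\cO_{X'}$. Every action of a connected algebraic group on $X$ descends uniquely to $X'$.
\item[(A2)] (Nishi--Matsumura, in the form of \cite{B1}, Theorem 2.) Let $F=\Fb$, and let a smooth connected group $D$ act faithfully on a normal, integral, quasi-projective variety $X$. Let $L$ be the largest smooth connected affine normal subgroup of $D$. There is an equivariant morphism $X\to D/K$, for some subgroup $K\supset L$ with $K/L$ finite.
\item[(A3)] (Florence; \cite{F2}, Theorem 2.1.) Every linear algebraic group over $F$ is isomorphic to $\AAut(Y)$, where $Y$ is the blow-up of a projective space along a smooth closed $F$-subvariety.
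\item[(A4)] (\cite{K}, Theorems 3.35 and 3.36, Proposition 3.9.1.) Let $\carac(F)=0$, and let an algebraic group $H$ act on a reduced variety $Y$. Then $Y$ can be desingularised by blow-ups with $H$-stable centres, leaving its smooth locus unchanged. If $Y$ is smooth, $E\subset Y$ is a smooth $H$-stable divisor and $\mathcal I$ is an $H$-stable ideal sheaf cosupported in $E$, then $\mathcal I$ can be made invertible by blow-ups with smooth $H$-stable centres lying over $E$, each having simple normal crossings with the total transform of $E$.
\end{itemize}

\subsection{Ample line bundles.}
The group $\AAut(X,[\cL])$ is of finite type, since the graphs of its elements all have the same Hilbert polynomial for $\cL\boxtimes\cL$. The existence of a linearised ample line bundle is preserved by blowing up a stable centre.

\begin{lem}\label{LemAmple}
Let an algebraic group $G$ act on a nice variety $X$.
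\begin{enumerate}
\item Some ample line bundle $\cL$ on $X$ has a $G(\Fb)$-invariant numerical class.
\item If $H^1(X,\cO_X)=0$, then $X$ has a $G$-linearised ample line bundle.
\end{enumerate}
\end{lem}

\begin{dem}
Start with any ample line bundle on $X$. Its numerical class is fixed by $G^0(\Fb)$, so it has a finite $G(\Fb)$-orbit. The sum over this orbit is ample, and invariant under $G(\Fb)$ and $\Aut(\Fb/F)$. It is the class of a line bundle defined over a finite extension of $F$. The norm $\cL$ of that bundle satisfies (1).

If $H^1(X,\cO_X)=0$, the Picard scheme of $X$ is \'etale, and numerically trivial line bundles are torsion. Hence some very ample power $\cM$ of $\cL$ defines a $G$-fixed point of the Picard scheme. The action of $G$ then extends to the projective space in which $|\cM|$ embeds $X$. The anticanonical bundle of that space is ample and linearised, which gives (2).
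\end{dem}

\section{Automorphisms of the anti-affine part.}\label{SecDelta}

In this section, $F=\Fb$. Let $D$ be the anti-affine part of $G$, let $L\subset D$ be its largest smooth connected affine subgroup, and let $\pi:D\to A_1:=D/L$ be the quotient map. The group $D$ is commutative, and we write its endomorphisms additively.

\begin{defi}
For a subgroup $K\subset D$, let $\Delta_K$ be the group of those automorphisms of the algebraic group $D$ which restrict to the identity on $K$.
\end{defi}

\begin{prop}\label{PropDelta}
Let $K\subset D$ be a subgroup containing $L$, with $K/L$ finite. Then $\Delta_K$ is finite if and only if $G$ is admissible.
\end{prop}

\begin{dem}
Since $G/D$ is affine, $B$ lies in $D$, and $D\to A$ is onto. The kernel of this map is affine, so it induces an isogeny $A_1\to A$. We may therefore replace $A/B$ by $A_1/\pi(B)$ in the definition of admissibility.

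Every homomorphism $A_1\to D$ lands in $B$. Hence every $\sigma\in\Delta_L$ can be written uniquely as
\[\sigma=\Id+\phi_\sigma\circ\pi,\qquad\phi_\sigma\in\Lambda:=\Hom_{gp}(A_1,B).\]
The group $\Lambda$ is free abelian of finite rank. Let $e\geq1$ kill $K/L$. If $\phi_\sigma\equiv\phi_{\sigma'}$ modulo $e\Lambda$, then $\sigma$ and $\sigma'$ agree on $K$, that is, $\sigma^{-1}\sigma'\in\Delta_K$. So $\Delta_K$ has finite index in $\Delta_L$, and we may assume $K=L$.

Consider the restriction map $\Delta_L\to\Aut_{gp}(B)$. An element $\sigma$ is in its kernel exactly when $\phi_\sigma$ vanishes on $\pi(B)$. Conversely, if $\phi\in\Lambda$ vanishes on $\pi(B)$, then $(\phi\pi)^2=0$, so $\Id+\phi\pi$ is invertible. The kernel is thus $\Hom_{gp}(A_1/\pi(B),B)$, which is finite only if it is zero.

It remains to see that the image has finite index. By Poincar\'e reducibility, there are $\psi\in\Lambda$ and $m\geq1$ with $\psi\pi|_B=m\Id$. Let $\tau\in\Aut_{gp}(B)$ be of the form $\Id+m\eta$, with $\eta\in\End(B)$. The endomorphism $\Id+\eta\psi\pi$ of $D$ induces $\tau$ on $B$ and the identity on $D/B$. It is therefore an automorphism, and it lies in $\Delta_L$. Such $\tau$ form a subgroup of finite index, because $\End(B)/m\End(B)$ is finite.
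\end{dem}

\begin{lem}\label{LemUsigma}
Let $X$ be a $D$-variety, $f:X\to D/K$ an equivariant morphism, and $Y$ its fibre at the origin. Then the action map $D\times Y\to X$ is a $K$-torsor. There is a homomorphism $\Delta_K\to\Aut(X)$, $\sigma\mapsto u_\sigma$, such that
\[u_\sigma(d\cdot y)=\sigma(d)\cdot y\quad\text{and}\quad u_\sigma\circ d\circ u_\sigma^{-1}=\sigma(d)\]
for all points $d$ of $D$ and $y$ of $Y$.
\end{lem}

\begin{dem}
The action map is the pull-back under $f$ of the torsor $D\to D/K$, with $K$ acting by $k\cdot(d,y)=(dk^{-1},k\cdot y)$. For $\sigma\in\Delta_K$, the automorphism $\sigma\times\Id$ commutes with this action, so it descends to $X$. The second formula follows from the first.
\end{dem}

\section{Automorphisms of induced varieties.}\label{SecInd}

The field $F$ is arbitrary again, and $D$ still denotes the anti-affine part of $G$.

\begin{lem}\label{LemSupp}
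There is a linear subgroup $H\subset G$ such that, setting $K:=D\cap H$:
\begin{enumerate}
\item $G=DH$, and $Q:=D/K\simeq G/H$ is an abelian variety;
\item the group $\Delta_{\overline K}$ is torsion-free.
\end{enumerate}
\end{lem}

\begin{dem}
Take $N$ as in (S2), and let $D'$ be the image of $D$ in $G/N$. The quotient $(G/N)/D'$ is affine and proper, hence finite. By (S3), $G/N=D'\Phi$ with $\Phi$ finite. The preimage $H_1\subset G$ of $\Phi$ is affine, and $G=DH_1$. Put $K_1:=D\cap H_1$. The group $Q_1:=D/K_1$ is smooth, connected, and a quotient of the proper group $D'$. So it is an abelian variety.

Choose an odd prime $\ell\neq\carac(F)$, and let $K\subset D$ be the preimage of $Q_1[\ell]$. It is affine and normalised by $H_1$. Then $H:=KH_1$ is an affine subgroup with $D\cap H=K$, and (1) holds.

Let $\sigma\in\Delta_{\overline K}$ have finite order. It induces an automorphism of $\overline{Q_1}$ of finite order, trivial on $\ell$-torsion. This automorphism is the identity: indeed $\Aut_{gp}(\overline{Q_1})$ acts faithfully on the $\ell$-adic Tate module, and the kernel of $\GL_r(\Z_\ell)\to\GL_r(\Z/\ell)$ is torsion-free for all $r$. Thus $\sigma-\Id$ maps $\overline D$ to the affine group $\overline{K_1}$. As $\cO(\overline D)=\Fb$, we get $\sigma=\Id$.
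\end{dem}

Fix $H$, $K$ and $Q$ as in the Lemma. Let $Y$ be a nice $H$-variety with an $H$-linearised ample line bundle. By descent along the $H$-torsor $G\to Q$ (\cite{MFK}, Proposition 7.1), the quotient
\[X:=G\times^HY=(G\times Y)/H\]
is a quasi-projective $G$-scheme, with an equivariant morphism $f:X\to Q$ whose fibre at the origin is $Y$. The pull-back of $f$ to $G$ is the projection $G\times Y\to G$. Hence $f$ is smooth and proper, and $f_*\cO_X=\cO_Q$. It follows that $X$ is nice, whether or not $G$ is smooth, and that
\begin{equation}\label{EqDim}
\dim(X)-\dim(G)=\dim(Y)-\dim(H).
\end{equation}

\begin{prop}\label{PropInd}
Assume that $H\to\AAut(Y)$ is an isomorphism, and that every morphism $\overline Y\to\overline Q$ is constant. Then $G\to\AAut(X)$ is an open immersion, and the map
\[G(\Fb)\times\Delta_{\overline K}\to\Aut(\overline X),\qquad(g,\sigma)\mapsto g\circ u_\sigma\]
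is bijective.
\end{prop}

\begin{dem}
We may assume $F=\Fb$. Let $R$ be an $F$-algebra. An element of $G(R)$ that stabilises $Y_R$ fixes the origin of $Q$, so it lies in $H(R)$. If it induces the identity on $Y_R$, it is therefore trivial. In particular, $G\to\AAut(X)$ has trivial kernel, and we view $G$ as a closed subgroup of $\AAut(X)$.

We first show that $\mathcal A:=\AAut^0(X)$ equals $G^0$. By (S1) applied to $\mathcal A$, the subgroup $D$ is central in $\mathcal A$. By (A1), there is a homomorphism
\[f_*:\mathcal A\to\AAut^0(Q)=Q,\]
extending the quotient map $D\to Q$. Let $N$ be its kernel, so that $\mathcal A=DN$. The group $\mathcal A/DN^0$ is connected, and is a quotient of the \'etale group $N/N^0$. Hence $\mathcal A=DN^0$. Restriction to $Y$ gives a homomorphism $r:N\to\AAut(Y)=H$, which maps $N^0$ into $H^0\subset G^0\subset\mathcal A$. For $u\in N^0(R)$, the automorphisms $u$ and $r(u)$ of $X_R$ agree on $Y_R$, and both commute with $D_R$. Since $D\times Y\to X$ is faithfully flat, they are equal. Thus $N^0\subset G^0$, and $\mathcal A=G^0$. So $G$ is open in $\AAut(X)$.

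Now let $u\in\Aut(X)$. The morphism $f\circ u|_Y$ is constant. After composing $u$ on the left with an element of $D(F)$, we have $u(Y)\subset Y$, hence $u(Y)=Y$. After composing further with an element of $H(F)$, we have $u|_Y=\Id$. Conjugation by $u$ preserves $\mathcal A=G^0$, so it induces an automorphism $\sigma$ of its anti-affine part $D$. Then
\[u(d\cdot y)=\sigma(d)\cdot y\]
on functors of points. For $k\in K(R)$, this shows that $k^{-1}\sigma(k)$ induces the identity on $Y_R$. By the first paragraph, $\sigma(k)=k$. Thus $\sigma\in\Delta_K$ and $u=u_\sigma$, which proves surjectivity.

Finally, suppose that $u_\sigma\in G(F)$. Being the identity on $Y$, it is trivial. Then $\sigma$, which is conjugation by $u_\sigma$, is trivial too. This proves injectivity.
\end{dem}

\section{Curves with prescribed automorphisms.}\label{SecCurve}

In Sections \ref{SecCurve} to \ref{SecLin}, we assume $\carac(F)=0$. We need a variant of Bragg's theorem \cite{Bg}, with control on a covering and on its Jacobian.

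\begin{prop}\label{PropCurve}
Let $\Gamma$ be a finite $F$-group, $\Gamma_0\subset\Gamma$ a normal subgroup, $\Gamma':=\Gamma/\Gamma_0$, and let $Q$ be an abelian variety over $F$. There is a nice $F$-curve $C$, with a free action of $\Gamma$, such that:
\begin{enumerate}
\item the curve $C':=C/\Gamma_0$ has genus $\geq2$, and $\Aut(\overline{C'})=\Gamma'(\Fb)$;
\item every morphism $\overline C\to\overline Q$ is constant.
\end{enumerate}
\end{prop}

\begin{dem}
\emph{Step 1: a family of curves.} Let $\nu$ be the order of $\Gamma$, let $W$ be the sum of $\nu+2$ copies of its regular representation, and write $\P(W)=\P^N$. Note that $N\geq2$. Let $Z\subset\P^N$ be the closed set of lines spanned by a vector whose $\nu$ translates under $\Gamma(\Fb)$ are linearly dependent. The kernel in $\overline W$ of a non-zero element of the group algebra has codimension $\geq\nu+2$. Up to scalars, these elements form a $\P^{\nu-1}$. Hence $Z$ has codimension $\geq3$. Outside $Z$, the action is free.

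Let $I_m$ be the space of invariant forms of degree $m$ on $W$. Fix a multiple $d\geq4$ of $\nu$, such that $I_{jd}$ embeds $\P^N/\Gamma$ in a projective space for all $j\geq1$. Let $T$ be the affine space $I_d^{N-2}\times I_{3d}$. A point $t=(f_1,\ldots,f_{N-1})$ of $T$ defines a $\Gamma$-stable subscheme $C_t\subset\P^N$. By Bertini's theorem, for general $t$ it is a smooth complete intersection curve, hence nice, and it is disjoint from $Z$. Its genus is $\geq2$ by adjunction, and so is that of its \'etale quotient $C_t/\Gamma_0$.

\emph{Step 2: condition (1) holds for $t$ in a dense open $U\subset T$.} The automorphism scheme of a family of stable curves is finite and unramified over the base (\cite{DM}, Theorem 1.11), so the order of its geometric fibres is upper semicontinuous. It therefore suffices to find one geometric point $t$, such that $C_t$ is a curve disjoint from $Z$, and $C_t/\Gamma_0$ is stable with automorphism group $\Gamma'$.

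Work over $\Fb$. Choose $f_1,\ldots,f_{N-2}$ cutting out a smooth surface $S$ disjoint from $Z$. Let $\phi_1\in I_d$ and $\phi_2\in I_{2d}$ have algebraically independent coordinates, in an algebraically closed extension of $\Fb$. They cut out smooth connected curves $C_1,C_2\subset S/\Gamma_0$, which meet transversally in a non-empty set. By adjunction, $2\leq g(C_1)<g(C_2)$. For $t:=(f_1,\ldots,f_{N-2},\phi_1\phi_2)$, the curve $C_t/\Gamma_0=C_1\cup C_2$ is thus stable. Its automorphisms preserve $C_1$, $C_2$ and $C_1\cap C_2$.

Let $\alpha$ be an automorphism of $C_1$ that is not in $\Gamma'$. It is defined over the algebraic closure $\Omega$ of $\Fb(\phi_1)$, because $\AAut(C_1)$ is finite. Pick $x\in C_1(\Omega)$ with $\alpha(x)\notin\Gamma'x$. Some form in $I_{2d}\otimes\Omega$ vanishes at $x$ and not at $\alpha(x)$. So the forms that cut out on $C_1$ a divisor not preserved by $\alpha$ make up a non-empty open set, defined over $\Omega$. Since $\phi_2$ is generic over $\Omega$, we conclude that $\alpha$ does not preserve $C_1\cap C_2$. The same argument applies with $C_1$ and $C_2$ exchanged.

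An automorphism of $C_1\cup C_2$ thus acts on each $C_i$ by some $s_i\in\Gamma'$. The elements $s_1,s_2$ agree on $C_1\cap C_2$, where $\Gamma'$ acts freely. So $s_1=s_2$, as required.

\emph{Step 3: for some $t_0\in T(F)$, the curve $\overline{C_{t_0}}$ is a nodal union of lines.} The norm $\prod_{s\in\Gamma(\Fb)}s\lambda$ of a linear form $\lambda$ on $W$ belongs to $I_\nu$. Let each $f_i$ be a product of such norms, using a new general linear form $\lambda_j$ for each factor. As $F$ is infinite, the $\lambda_j$ can be chosen over $F$. Over $\Fb$, the hypersurface $f_i=0$ is a union of hyperplanes $s\lambda_j=0$, which we count by their indices $(s,j)$. Picking one hyperplane for each $i$ gives a general line, which misses $Z$. The support of $\overline{C_{t_0}}$ is the union of these lines.

For $x\notin Z$, the equations $(s\lambda_j)(x)=0$ are independent linear conditions on the family $(\lambda_j)$, by definition of $Z$. By a dimension count, for general $(\lambda_j)$, no point outside $Z$ lies on $N+1$ of the hyperplanes. So a point of $\overline{C_{t_0}}$ lies on $N-1$ or on $N$ of them. In the first case, it is a smooth point. In the second case, the $N$ hyperplanes are independent. Otherwise, they would all contain a line of $\overline{C_{t_0}}$, and one more hyperplane would meet this line in a point lying on $N+1$ hyperplanes. The curve then has local equations $x_1x_2=x_3=\dots=x_N=0$, so the point is a node.

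\emph{Step 4: specialisation.} Pick $t_1\in U(F)$. Choose a normal, finitely generated subring $R\subset F$ containing the coefficients of the forms in $t_0$ and $t_1$. After localising $R$, we may assume that $Q$ comes from an abelian scheme over $R$, and that $t_0$ defines a subscheme of $\P^N_R$ whose geometric fibres are nodal unions of lines. Let $p$ be a prime number that is not invertible in $R$, and let $\mathfrak p$ be a minimal prime over $pR$. Then $R_{\mathfrak p}$ is a discrete valuation ring. For $k\gg0$, the point
\[t:=t_0+p^k(t_1-t_0)\]
lies in $U$. Set $C:=C_t$.

The equations $t$ define a flat projective curve over $R_{\mathfrak p}$, whose geometric special fibre is a nodal union of lines. So the Jacobian of its generic fibre has purely toric reduction (\cite{BLR}, 9.2/8 and 9.4/1), whereas $Q$ has good reduction. Both properties persist under finite extensions and pass to isogeny factors, and no non-zero abelian variety has both. Every homomorphism $\mathrm{Jac}(\overline C)\to\overline Q$ is defined over a finite extension of $\mathrm{Frac}(R)$, hence is zero. This proves (2).
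\end{dem}

\section{Two rigidity lemmas.}\label{SecRigid}

\subsection{Marking components of fibres.}

Resolving a rational map creates divisors that we do not control, and which automorphisms might permute. The next Lemma deals with this.

Let $H$ be an algebraic group. Let $f:Y\to C'$ be a surjective $H$-equivariant morphism from a nice variety to a nice curve, with geometrically connected fibres. Fix a finite $H$-stable closed subset $\Sigma\subset C'$.

\begin{defi}
A \emph{vertical component} is an irreducible component of a geometric fibre of $f$ over $\Sigma$. Its \emph{multiplicity} is its coefficient in that fibre. An \emph{orbit} is an orbit of vertical components under $H(\Fb)\rtimes\Gal(\Fb/F)$. Say that $f$ is \emph{strict} if the vertical components form a simple normal crossing divisor, and distinct members of an orbit are disjoint.
\end{defi}

\begin{lem}\label{LemMark}
Assume that $f$ is strict. After a sequence of blow-ups with smooth $H$-stable centres lying over $\Sigma$, every automorphism of $\overline Y$ over $\overline{C'}$ preserves each orbit of components of multiplicity one.
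\end{lem}

\begin{dem}
Identify an orbit $O$ with the union of its members. This is a smooth $H$-stable divisor defined over $F$. Let $m(O)$ be the common multiplicity of its members. Suppose that two distinct orbits $O$ and $O'$ meet. Then every member of $O$ meets $O'$, and $O\cap O'$ is smooth of codimension two. Blowing it up preserves strictness, and makes $O$ and $O'$ disjoint. All new components have multiplicity $m(O)+m(O')$, and every member of $O$ meets one of them. We use only blow-ups of this kind, so we never create components of multiplicity one.

First, make the components of multiplicity one pairwise disjoint. Let $O_1,\ldots,O_s$ be the orbits of multiplicity one whose members lie in reducible fibres. Since fibres are connected, a member of $O_j$ meets some other vertical component. Let $\mu_j\geq2$ be the largest multiplicity of such a neighbour. It does not depend on the chosen member.

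Choose an orbit $O'$ of multiplicity $\mu_j$ that meets $O_j$, and blow up $O_j\cap O'$. This increases $\mu_j$ by one. For $k\neq j$ it does not change $\mu_k$, because the centre is disjoint from $O_k$. By repeating this operation, we make $\mu_1,\ldots,\mu_s$ pairwise distinct.

An automorphism over $\overline{C'}$ preserves each fibre, as well as multiplicities and incidences. So it preserves each $O_j$. The remaining components of multiplicity one are whole fibres, and are preserved too.
\end{dem}

\subsection{Birational maps of a product.}

Call a birational map \emph{small} if it restricts to an isomorphism between two open subsets whose complements have codimension $\geq2$.

\begin{lem}\label{LemConst}
Assume $F=\Fb$. Let $C$ be a nice curve, and $V$ a nice variety with $H^1(V,\cO_V)=0$. Every small birational self-map $u$ of $C\times V$ over $C$ is of the form $\Id\times\phi$, for a birational self-map $\phi$ of $V$.
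\end{lem}

\begin{dem}
Let $p$ and $q$ be the projections to $V$ and $C$, and let $\cM$ be very ample on $V$. The line bundle $u^*p^*\cM$ extends uniquely to $C\times V$. Since $H^1(V,\cO_V)=0$, it is of the form $p^*\cM'\otimes q^*\mathcal N$ (\cite{Ha}, Exercise III.12.6). Sections of line bundles extend across subsets of codimension $\geq2$. So $u^*$ induces an isomorphism of direct images on $C$,
\[H^0(V,\cM)\otimes\cO_C\simeq H^0(V,\cM')\otimes\mathcal N.\]
As a direct summand of a trivial bundle on a projective curve, $\mathcal N$ is trivial. Hence the sections that define $p\circ u$ are pulled back from $V$, and $p\circ u$ factors through $p$.
\end{dem}

\section{Linear groups in optimal dimension.}\label{SecLin}

Let $H$ be a linear algebraic group, and $Q$ an abelian variety, over the field $F$ of characteristic zero. By (S3), there is a finite subgroup $\Gamma\subset H$ with $H=H^0\Gamma$. Set $\Gamma_0:=\Gamma\cap H^0$, so that $\Gamma':=\Gamma/\Gamma_0=H/H^0$. Take $C$ and $C'$ as in Proposition \ref{PropCurve}. The group $H$ acts on $C'$ through $\Gamma'$.

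\subsection{A first model.}

Embed $H$ in some $\GL_m$, and take its closure in $\P(\mathrm M_m\oplus F)\times\Gamma'$. The action of $H\times H$ by left and right translations extends to this closure. Desingularising by (A4), we get a smooth projective $(H\times H)$-variety $V$, containing $H$ as a dense open subset. It has a linearised ample line bundle $\cM$, and an equivariant morphism $V\to\Gamma'$, $v\mapsto[v]$. The fibre $V^0$ at $1$ is a nice compactification of $H^0$. Connected linear groups are unirational in characteristic zero (\cite{Bo}, Theorem 18.2). So $V^0$ is unirational, and $H^1(V^0,\cO)=0$.

Let $s\in\Gamma$ and $h\in H$ act on $C\times V$ by
\[s\cdot(c,v)=(sc,vs^{-1}),\qquad h\cdot(c,v)=(c,hv).\]
These actions commute, and the first one is free. Define
\[Y_0:=(C\times V)/\Gamma,\qquad f_0:Y_0\to C',\quad(c,v)\mapsto[v]\cdot(c\bmod\Gamma_0).\]
The morphism $f_0$ is $H$-equivariant. Since $Y_0=(C\times V^0)/\Gamma_0$, the pull-back of $f_0$ along the \'etale cover $C\to C'$ is the projection $C\times V^0\to C$. So $Y_0$ is nice, of dimension $\dim(H)+1$. The action of $H$ is faithful, being free on $(C\times H)/\Gamma$. The bundle $\omega_C\boxtimes\cM$ descends to an $H$-linearised ample line bundle on $Y_0$.

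\subsection{Varying right translations.}

Let $\Gamma$ act on $H^0$ by conjugation, and let $\gamma:C\dashrightarrow H^0$ be a $\Gamma$-equivariant rational map, defined over $F$. The formula
\[(c,v)\mapsto(c,v\gamma(c))\]
commutes with both actions above. It defines an $H$-equivariant birational self-map $\theta_\gamma$ of $Y_0$ over $C'$, which is an automorphism outside finitely many fibres.

Let $H_\gamma\subset\overline{H^0}$ be the closed subgroup generated by the elements $\gamma(c)\gamma(c')^{-1}$, for $c,c'$ in a dense open subset of $\overline C$ where $\gamma$ is defined. It does not depend on this open subset. It is connected, being generated by an irreducible set containing $1$.

\begin{lem}\label{LemGen}
There are finitely many such maps $\gamma_1,\ldots,\gamma_r$, such that the subgroups $H_{\gamma_i}$ generate $\overline{H^0}$.
\end{lem}

\begin{dem}
A subgroup generated by finitely many $H_\gamma$ is closed and connected. One of maximal dimension therefore contains all $H_\gamma$, and it suffices to show that the union of all $H_\gamma$ is dense.

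Set $E:=F(C/\Gamma)$. The generic fibre of $(C\times H^0)/\Gamma\to C/\Gamma$ is a connected linear $E$-group, so it is dominated by an open subset of some $\A^e_E$. Pulling back to $C$, we get a $\Gamma$-equivariant rational map
\[\Psi:C\times\A^e\dashrightarrow H^0,\]
with $\Gamma$ acting trivially on $\A^e$, such that $\Psi(c,\cdot)$ is a dominant rational map for all but finitely many $c\in C(\Fb)$. Fix two such points $c,c'$, lying over distinct closed points $x,x'$ of $C/\Gamma$. Let $a,a'\in F^e$ be such that $\Psi$ is defined at $(c,a)$ and $(c',a')$. By the Chinese remainder theorem, some $z\in E^e$ is regular at $x$ and $x'$, with values $a$ and $a'$. Then $\gamma:=\Psi(\cdot,z(\cdot))$ is an equivariant rational map, and $H_\gamma$ contains $\Psi(c,a)\Psi(c',a')^{-1}$. As $F$ is infinite, these elements are dense when $a$ and $a'$ vary.
\end{dem}

\subsection{Linear groups as automorphism groups.}

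\begin{prop}\label{PropLin}
There is a nice $H$-variety $Y$ of dimension $\dim(H)+1$, with an $H$-linearised ample line bundle, such that $H\to\AAut(Y)$ is an isomorphism, and every morphism $\overline Y\to\overline Q$ is constant.
\end{prop}

\begin{dem}
\emph{Construction.} Take $\gamma_1,\ldots,\gamma_r$ as in Lemma \ref{LemGen}. Set $\theta_i:=\theta_{\gamma_i}$ and $\theta_0:=\Id$. Choose a finite $H$-stable closed subset $\Sigma\subset C'$, such that all $\gamma_i$ are defined on the preimage $C^\circ\subset C$ of $C'-\Sigma$.

Fix a very ample $H$-linearised line bundle on $Y_0$. Each $\theta_i$ is then given by an $H$-stable linear system without fixed part. Its base ideal is $H$-stable, and cosupported in the smooth divisor $f_0^{-1}(\Sigma)$. Apply (A4) to this divisor and to the product of these ideals. The resulting morphism to $C'$ is strict. Indeed, each orbit lies in the strict transform of $f_0^{-1}(\Sigma)$, or in that of the exceptional divisor of a single blow-up, and these divisors are smooth. Now apply Lemma \ref{LemMark}.

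We obtain an $H$-equivariant birational morphism $\beta:Y\to Y_0$, with $Y$ nice and carrying an $H$-linearised ample line bundle. Each
\[\beta_i:=\theta_i\circ\beta:Y\to Y_0\qquad(0\leq i\leq r)\]
is an $H$-equivariant birational \emph{morphism} over $C'$, and an isomorphism over $C'-\Sigma$. Set $f:=f_0\circ\beta$.

The general fibre of $f$ is geometrically unirational. So every morphism from $\overline Y$ to $\overline Q$ or to $\overline{C'}$ factors through $f$. By Proposition \ref{PropCurve}(2), the morphisms $\overline Y\to\overline Q$ are constant.

\emph{Automorphisms.} The action of $H$ on $Y$ is faithful, and $\AAut(Y)$ is reduced since $\carac(F)=0$. It thus suffices to show that every $u\in\Aut(\overline Y)$ comes from $H(\Fb)$. By the previous paragraph, $u$ descends to an automorphism of $\overline{C'}$. By Proposition \ref{PropCurve}(1), after composing with an element of $H(\Fb)$, we may assume that $u$ is an automorphism over $\overline{C'}$.

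Fix $i$. For $c\in\Sigma(\Fb)$, the fibre $f_0^{-1}(c)$ is a prime divisor on the smooth variety $\overline{Y_0}$, so $\beta_i$ is an isomorphism over its generic point. Its strict transform $P_{i,c}$ under $\beta_i$ is a vertical component of multiplicity one. Since $\beta_i$ is $H$-equivariant and defined over $F$, the set $\{P_{i,c}\}_c$ is a union of orbits. It has one member in each fibre over $\Sigma$. By Lemma \ref{LemMark}, $u(P_{i,c})=P_{i,c}$ for all $c$. Consequently,
\[u_i:=\beta_i\circ u\circ\beta_i^{-1}\]
is a small birational self-map of $\overline{Y_0}$, biregular over $C'-\Sigma$. By Lemma \ref{LemConst}, its pull-back to $\overline C\times\overline{V^0}$ is $\Id\times\phi_i$, for an automorphism $\phi_i$ of $\overline{V^0}$.

Write $\rho_g$ for the right translation $v\mapsto vg$. The relation $u_i=\theta_iu_0\theta_i^{-1}$ says that
\[\phi_i=\rho_{\gamma_i(c)}\circ\phi_0\circ\rho_{\gamma_i(c)}^{-1}\qquad\text{for all }c\in C^\circ(\Fb).\]
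The left side does not depend on $c$. Hence $\phi_0$ commutes with the right translation by $\gamma_i(c)\gamma_i(c')^{-1}$, for all $c,c'\in C^\circ(\Fb)$ and $1\leq i\leq r$. By the choice of the $\gamma_i$, it commutes with all right translations by $H^0(\Fb)$. It therefore preserves their open orbit $\overline{H^0}$, and is the left translation by $h:=\phi_0(1)$. Thus $u=h$.
\end{dem}

\section{Proof of Theorem \ref{MainTh}.}\label{SecProof}

\subsection{Necessity of the condition.}

Suppose that $G=\AAut(X)$, with $X$ nice. We may assume $F=\Fb$. By (A2), applied to the anti-affine part $D$ of $G$, there is an equivariant morphism $X\to D/K$, with $K\supset L$ and $K/L$ finite. By Lemma \ref{LemUsigma}, every $\sigma\in\Delta_K$ is conjugation by an element $u_\sigma$ of $G(F)$. Since $G^0$ centralises $D$, the group $G(F)$ acts on $D$ through a finite quotient. So $\Delta_K$ is finite, and $G$ is admissible by Proposition \ref{PropDelta}.

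\subsection{Construction of the variety.}

Let $G$ be arbitrary. Take $H$, $K$ and $Q$ as in Lemma \ref{LemSupp}, and choose $Y$ as follows.
\begin{itemize}
\item If $\carac(F)=0$, let $Y$ be given by Proposition \ref{PropLin}.
\item If $\carac(F)>0$, let $Y$ be given by (A3), applied to $H$. It is nice and rational, so every morphism $\overline Y\to\overline Q$ is constant. Also $H^1(Y,\cO_Y)=0$, so $Y$ has an $H$-linearised ample line bundle by Lemma \ref{LemAmple}(2).
\end{itemize}
In both cases, Proposition \ref{PropInd} applies to the nice variety $X:=G\times^HY$. Thus $G$ is open in $\AAut(X)$, and the $u_\sigma$, for $\sigma\in\Delta_{\overline K}$, are a system of representatives for the cosets of $G(\Fb)$ in $\Aut(\overline X)$.

Suppose that $G$ is admissible. Since $K$ is affine and $D/K$ is an abelian variety, $\overline K$ contains $L$ with finite quotient. By Proposition \ref{PropDelta}, $\Delta_{\overline K}$ is finite. It is also torsion-free, hence trivial. So $G=\AAut(X)$, which completes the proof of (1).

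In general, take $\cL$ as in Lemma \ref{LemAmple}(1). Then $G$ is an open subgroup of $\AAut(X,[\cL])$. As the latter is of finite type, the $\sigma\in\Delta_{\overline K}$ such that $u_\sigma$ fixes $[\cL]$ form a finite subgroup. This subgroup is again trivial, so $G=\AAut(X,[\cL])$. This proves (2).

If $\carac(F)=0$, then $\dim(X)=\dim(G)+1$ by \eqref{EqDim}. This proves (3). \hfill$\square$

\subsection{Sharpness.}

\begin{rem}\label{RemSharp}
Let $\carac(F)=0$ and $n\geq0$. The linear group $\Gm^n\times\Z/2$ acts faithfully on no nice variety $X$ of dimension $\leq n$. Indeed, a faithful torus action is generically free, so $\Gm^n$ would have a dense free orbit in $\overline X$. An automorphism commuting with the torus is a translation on this orbit, hence belongs to the torus.

The bound is also sharp for realising connected groups of dimension $n\geq1$ as $\AAut^0(X)$. Take $G=\Gm\times A$, with $A$ an abelian variety of dimension $n-1$, acting faithfully on a nice $X$ of dimension $\leq n$. Work over $\Fb$. By (A2), $X=G\times^KY$, with $K^0=\Gm$ and $Y$ smooth and projective of dimension $\leq1$. Replacing $K$ by the stabiliser of a component, we may assume $Y$ connected. The commutative group $K$ acts faithfully on $Y$, which forces $Y=\P^1$ and $K=\Gm$. Then $X=\P^1\times A$, and $\AAut^0(X)\neq G$.
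\end{rem}

\begin{rem}\label{RemCharp}
If $\carac(F)=p$, no bound in terms of $\dim(G)$ exists. A faithful action of $\mu_p^r$ on a nice $X$ grades the field $E:=\Fb(X)$ by $(\Z/p)^r$, with all graded pieces non-zero. The piece of degree zero contains $E^p$, so $p^r\leq[E:E^p]=p^{\dim(X)}$. We do not know whether item (3) of Theorem \ref{MainTh} holds for \emph{smooth} groups in positive characteristic.
\end{rem}

\end{document}
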